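\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newcommand\A{\mathcal A}
\newcommand\G{\mathcal G}
\newcommand\down{{\downarrow}}
\newcommand\MMRV{{\sf MMRV}}
\newcommand\eps{\varepsilon}
\newcommand\oR{{\sf R}}
\newcommand\oL{{\sf L}}
\newcommand\oE{{\sf E}}
\newcommand\oV{{\sf V}}
\newcommand\oZ{{\sf Z}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}
\newtheorem*{problem}{Problem}

\title{\bf Secret sharing on graphs:\\ duality and undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The total size of a secret sharing scheme is the sum of the share sizes,
measured in units of the secret. We show that finding the optimal total size
for a graph is as hard as describing the entropy region. From any balanced
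linear inequality between entropies we compute a graph and an integer such
that the inequality is valid if and only if that integer is the optimal total
size for the graph. The lower bound is compatible with duality. It follows
that, for perfect schemes, some graph is strictly cheaper than its dual access
structure, and that on this graph all linear schemes are suboptimal. Moreover,
no algorithm can decide whether a graph and its dual have the same optimal
total size, or whether a given integer is a lower bound on the total size.
\end{abstract}

\section{Introduction}

In secret sharing on a graph the participants are the vertices. A set of them
recovers the secret if it contains an edge, and learns nothing otherwise.
Optimal share sizes are known for several infinite families, such as trees
and certain graphs of large girth \cite{trees,lu-fu,girth}. In these results a
linear scheme meets a lower bound derived from the Shannon inequalities, and
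both tools are invariant under duality. Whether optimal share sizes themselves
are invariant is an old question. Csirmaz \cite{csirmaz}, building on an
example of Kaced \cite{kaced}, gave a negative answer for the largest share in
a relaxed model which tolerates negligible errors. His access structure comes
from a matroid on $175$ points.

This paper shows that graphs, with perfect schemes, already contain the whole
difficulty of the entropy region. Theorem~\ref{thm:graph} turns an arbitrary
balanced inequality between entropies into a bound on the total share size of
a graph. If the inequality is valid, the bound is exact. If it is not, any
counterexample gives a perfect scheme which beats the bound. Applied to
Kaced's example, the theorem produces a graph which is cheaper than its dual
(Corollary~\ref{corr:gap}). The main result, Theorem~\ref{thm:main}, is that
duality fails in a way no algorithm can predict: it is undecidable whether a
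graph and its dual have the same optimal total size. Deciding whether a given
integer is a lower bound on the total size of a graph is impossible as well.

All results concern the total share size, or equivalently the average
information ratio. We do not obtain them for the largest share, which is the
measure used in \cite{csirmaz}.

The published undecidability results closest to ours are about conditional
information inequalities \cite{li,kuhne-yashfe} and about recognizing almost
entropic matroids \cite{yashfe}. The latter bears on almost ideal access
structures. It says nothing about graphs, where the only connected ideal ones
are complete multipartite \cite{brickell-davenport}, and it does not separate
a structure from its dual. We need a statement about unconditional
inequalities instead, and prove it in full as Lemma~\ref{lemma:machine}.

The reader is assumed to know the basics of polymatroids and secret sharing,
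as presented in \cite{csirmaz}. Unions of sets are written by juxtaposition,
and elements are identified with singletons. Section~\ref{sec:prelim} collects
the definitions and the quoted results. Section~\ref{sec:graph} translates
inequalities into graphs, and Section~\ref{sec:main} translates computations
into inequalities. Related work and open problems are discussed in
Section~\ref{sec:conclusion}. The proof of Lemma~\ref{lemma:calculus} is in
the Appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Polymatroids}

A \emph{polymatroid} is a monotone submodular function $f$ on the subsets of a
finite ground set $M$, with $f(\emptyset)=0$. We write
$$
 f(A|B)=f(AB)-f(B),\qquad f(A;B|C)=f(A|C)-f(A|BC),
$$
and omit $C$ when it is empty. If $N$ and $C$ are disjoint, the polymatroid
$A\mapsto f(A|C)$ on $N$ is a \emph{minor} of $f$. The \emph{tightening} of
$f$ is
$$
 f\down(A)=f(A)-\sum_{i\in A}f(i\,|\,M{-}i).
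$$
A set function is \emph{modular} if it is additive on disjoint sets. Thus $f$
is the sum of $f\down$ and a modular polymatroid.

Jointly distributed finite random variables $\xi=\langle\xi_i:i\in M\rangle$
define the \emph{entropic} polymatroid $f_\xi(A)=H(\xi_A)$. Limits of entropic
polymatroids are \emph{almost entropic}, or \emph{aent}. They form a convex
cone, and minors and tightenings of aent polymatroids are aent \cite{entreg}.
We use the Ahlswede--K\"orner lemma in the following form, see
\cite[Lemma~5]{MMRV} and \cite{kaced-equiv}. The passage from entropic to aent
polymatroids is by compactness.

\begin{lemma}\label{lemma:AK}
Let $f$ be aent, and $A,B,C\subseteq M$. Then $f$ has an aent extension by a
new element $v$ such that $f(v|AB)=0$, and $f(Y|v)=f(Y|C)$ for $Y=A$, $B$ and
$AB$.\qed
\end{lemma}

A \emph{form} is an expression $J(f)=\sum_Ac_Af(A)$ with integer coefficients.
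It is \emph{valid} if it is non-negative on all entropic, and hence on all
aent, polymatroids. It is \emph{balanced} if it vanishes on modular functions.
Restricting attention to balanced forms loses nothing \cite{chan}: $J$ is
valid if and only if it is non-negative on modular polymatroids and the
balanced form $f\mapsto J(f\down)$ is valid.

\subsection{Secret sharing}

Let $\A$ be an access structure on the participant set $P$, and let $s\notin
P$ denote the secret. A polymatroid $f$ on $sP$ with $f(s)>0$ \emph{realizes}
$\A$ if $f(s|A)=0$ for qualified sets $A$, and $f(s|A)=f(s)$ for the others.
A \emph{perfect scheme} is a distribution whose polymatroid realizes $\A$. We
identify a graph $G$ with the access structure whose unqualified sets are the
independent sets of $G$.

\begin{definition}[total size]\upshape
The \emph{total size} of $f$ is $\sum_{v\in P}f(v)/f(s)$. Its infimum over the
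entropic polymatroids realizing $\A$ is $\tau(\A)$, and over the aent ones it
is $\bar\tau(\A)$.
\end{definition}

Clearly $\bar\tau\le\tau$. The second quantity belongs to the relaxed model of
\cite{csirmaz}. Our lower bounds are proved for $\bar\tau$ and our upper
bounds for $\tau$, so all results hold in both models.

\begin{claim}\label{claim:basic}
Let $f$ realize the graph $G$ with $f(s)=1$, and let $vy$ be an edge.

\noindent{\upshape a)} $0\le f(v|ys)\le f(v)-1$.

\noindent{\upshape b)} If $Zv$ and $Zy$ are independent sets, then
$f(v;y|Zs)\ge1$. In particular $f(v|Zs)\ge1$.
\end{claim}
\begin{proof}
For a) use $f(v|ys)=f(v|y)+f(s|vy)-f(s|y)=f(v|y)-1$. For b),
\[
 f(v;y|Zs)-f(v;y|Z)=f(s|Zv)+f(s|Zy)-f(s|Zvy)-f(s|Z)=1.\qedhere
\]
\end{proof}

\subsection{Duals}

A set is qualified in the dual access structure $\A^\bot$ if its complement is
unqualified in $\A$. The dual of a set function $f$ on $M$ is
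$$
 f^\bot(A)=f(M{-}A)-f(M)+\sum_{i\in A}f(i).
$$
This operation is linear and sends modular functions to zero. The following
facts can be found in \cite[Section~2]{csirmaz}. If $f$ is a polymatroid, then
so is $f^\bot$, and
$$
 f^\bot\down=f^\bot,\qquad f^{\bot\bot}=f\down,\qquad f^\bot(i)\le f(i).
$$
If $f$ realizes $\A$, then $f^\bot$ realizes $\A^\bot$ and $f^\bot(s)=f(s)$.
The dual of a linearly representable polymatroid is linearly representable.

\begin{claim}\label{claim:minor}
Let $M$ be partitioned into $N$, $C$ and $R$. On the subsets of $N$ put
$g(A)=f^\bot(A|C)$ and $k(A)=f(A|R)$. Then $g-k^\bot$ is modular.
\end{claim}
\begin{proof}
Both functions are $f((N{-}A)R)-f(NR)$ plus a sum over $i\in A$. The summand
is $f(i)$ for $g$, and $f(i|R)$ for $k^\bot$.
\end{proof}

The dual of the form $J$ is $J^\bot(f)=J(f^\bot)$; it is always balanced. The
next theorem concerns the balanced form
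\begin{align*}
 \MMRV(f)={}&f(a;b|c)+f(b;c|a)+f(c;a|b)\\
            &+f(b;c|d)+f(b;c|e)+f(d;e)-f(b;c).
\end{align*}

\begin{theorem}[\cite{MMRV,kaced}]\label{thm:kaced}
$\MMRV$ is valid, and $\MMRV^\bot$ is not.\qed
\end{theorem}

A proof of the first statement, and a distribution on five bits which shows
the second, are also given in \cite{csirmaz}.

\section{Inequalities and graphs}\label{sec:graph}

\begin{theorem}\label{thm:graph}
From a balanced form $J$ one can compute a graph $G$ and an integer $r$ with
the following properties.

\noindent{\upshape a)} If $J$ is valid, then $\bar\tau(G)=\tau(G)=r$.

\noindent{\upshape b)} If $J$ is not valid, then $\tau(G)<r$.

\noindent{\upshape c)} If $J^\bot$ is valid, then
$\bar\tau(G^\bot)=\tau(G^\bot)=r$.
\end{theorem}

The variables of $J$ will appear as one-time pads, or keys, of the same size
as the secret. A participant who must know several keys pays for their joint
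entropy, which accounts for the positive terms of $J$. A participant who knows
one key, and also needs a key hidden from some others, can reuse the hidden
part of the first one. This accounts for the negative terms. The rest of the
graph forces every nearly optimal scheme to have this shape.

\subsection{The graph}

Let $N$ be the ground set of $J$. Expanding the negative terms by the chain
rule, write
\begin{equation}\label{eq:J}
 J(h)=\sum_{A\in\mathcal P}h(A)-\sum_{(i,B)\in\mathcal R}h(i|B).
\end{equation}
Here $\mathcal P$ and $\mathcal R$ are lists whose repeated entries are
treated as distinct, each $A$ is non-empty, and $i\notin B$. As $J$ is
balanced, $\sum_{A\in\mathcal P}|A|=|\mathcal R|$.

The set of \emph{keys} is $T=N\cup\mathcal R$. There is a \emph{holder} $b_i$
for each $i\in N$, a holder $b_A$ for each $A\in\mathcal P$, and a holder
$b_t$ for each $t\in\mathcal R$. With respect to a key, every holder is an
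\emph{owner}, an \emph{eavesdropper}, or a \emph{stranger}.
\begin{itemize}\setlength\itemsep{0pt}
\item The key $i\in N$ is owned by $b_i$, by each $b_A$ with $i\in A$, and by
each $b_t$ with $t$ of the form $(i,B)$. It has no eavesdroppers.
\item The key $t=(i,B)$ is owned by $b_t$. Its eavesdroppers are the $b_j$
with $j\in B$.
\end{itemize}
In all other cases the holder is a stranger. Let $E_t$ be the set of
eavesdroppers of $t$, and let $\mu_b$ be the number of keys to which $b$ is a
stranger.

The vertices of the graph $G_0$ are the holders, two vertices $\alpha$ and
$\beta$, and three vertices $u_t$, $m_t$, $d_t$ for each key $t$. Its edges
are the following:
\begin{itemize}\setlength\itemsep{0pt}
\item $\alpha$, $\beta$ and all the $u_t$ form a clique;
\item $d_t$ is joined to $u_t$ and to $m_t$;
\item the owners of $t$ are joined to $u_t$;
\item the strangers to $t$ are joined to $u_t$ and to $m_t$.
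\end{itemize}
Call $\alpha$, $\beta$, the $m_t$ and the $d_t$ \emph{small} vertices. Let $n$
be the number of vertices of $G_0$. The graph $G$ arises from $G_0$ by
replacing each small vertex with $7n^3$ twins, and each $u_t$ with $n^2$
twins. Twins are non-adjacent and have the same neighbors. Finally,
$$
 r=7n^3(2+2|T|)+3n^2|T|+\sum_b\mu_b+|N|+2|\mathcal R|.
$$

\subsection{Upper bounds}

Let $F$ be a field with $2^\ell>|T|+2$ elements. A \emph{key system} is a
family $\langle k_t:t\in T\rangle$ of random elements of $F$ in which each
$k_t$ is uniform, and $k_{(i,B)}$ is independent of $\langle k_j:j\in
B\rangle$. Let $x_b$ be the tuple of keys owned by $b$. The \emph{cost} of the
system is $\sum_bH(x_b)/\ell$.

\begin{lemma}\label{lemma:scheme}
A key system of cost $|N|+2|\mathcal R|+\theta$ gives a perfect scheme for $G$
of total size at most $r+\theta$.
\end{lemma}
\begin{proof}
Choose the secret $s$, and further elements $z$ and $\kappa_t$ for $t\in T$,
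uniformly from $F$, independently of each other and of the keys. Fix distinct
non-zero field elements $c_\alpha$, $c_\beta$ and $c_t$. The shares are
\begin{align*}
 &\alpha:\ s+c_\alpha z,\qquad \beta:\ s+c_\beta z,\qquad
  m_t:\ s+\kappa_t,\qquad d_t:\ \kappa_t,\\
 &u_t:\ (s+c_tz,\ s+\kappa_t,\ s+k_t),\\
 &b:\ x_b\text{ and every $\kappa_t$ such that $b$ is a stranger to $t$}.
\end{align*}
Twins get the same share. Every edge recovers $s$, and the total size is as
stated.

Consider an independent set. Up to twins it has at most one vertex of the
clique, so it sees $z$ in at most one expression $s+cz$. If it sees
$s+\kappa_t$, then it contains neither $d_t$ nor a stranger to $t$, so it does
not see $\kappa_t$. If it sees $s+k_t$, then all of its holders are in $E_t$,
and their keys are jointly independent of $k_t$. Thus the pads which mask $s$
are jointly uniform, and independent of $s$ and of everything else the set
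sees. The set has no information on $s$.
\end{proof}

\begin{lemma}\label{lemma:upper}
$G$ has a linear scheme of total size at most $r$. If $J$ is not valid, then
$\tau(G)<r$.
\end{lemma}
\begin{proof}
For the first statement let the keys $k_i$, $i\in N$, be independent, and put
$k_{(i,B)}=k_i$. The cost is
$|N|+\sum_{A\in\mathcal P}|A|+|\mathcal R|=|N|+2|\mathcal R|$.

Now let $J(f_\xi)<0$. By continuity we may assume that all probabilities of
$\xi$ are multiples of $2^{-m}$. For each $i$ partition $\{0,1\}^m$ into
blocks whose relative sizes are the probabilities of the values of $\xi_i$.
Given $\xi$, pick $\eta_i$ uniformly from the block of $\xi_i$, independently
for different $i$. Each $\eta_i$ is uniform on $\{0,1\}^m$, and $f_\eta-f_\xi$
is modular. So $h=f_\eta/m$ satisfies $h(i)=1$ and $J(h)<0$.

Take $\nu$ independent copies of $\eta$, put $\ell=m\nu$, and let $k_i$
consist of the $\nu$ copies of $\eta_i$. It remains to define $k_t$ for
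$t=(i,B)$. By privacy amplification \cite[Chapter~17]{csiszar-korner}, some
function of $k_i$ with $\ell h(i|B)-o(\ell)$ output bits is within statistical
distance $o(1)$ of a uniform string independent of $k_B$, as $\nu\to\infty$.
Append fresh random bits to get a string $k'$ of length $\ell$. For each value
of $k_B$, couple $k'$ optimally with a uniform string $k_t$. Then $k_t$ is
exactly uniform and independent of $k_B$, and $\Pr(k_t\ne k')=o(1)$. By Fano's
inequality,
$$
 H(k_t|k_i)\le H(k'|k_i)+H(k_t|k')\le\ell\big(1-h(i|B)\big)+o(\ell).
$$
Do this for every $t\in\mathcal R$ with separate auxiliary randomness. By
(\ref{eq:J}) the cost of the resulting key system is at most
$$
 |N|+\sum_{A\in\mathcal P}h(A)+\sum_{(i,B)\in\mathcal R}\big(2-h(i|B)\big)+o(1)
 =|N|+2|\mathcal R|+J(h)+o(1).
$$
For large $\nu$, Lemma~\ref{lemma:scheme} gives total size below $r$.
\end{proof}

\subsection{The lower bound}

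The next lemma is stated for arbitrary polymatroids. This is what allows us to
apply it to the dual of a scheme.

\begin{lemma}\label{lemma:lower}
Let the polymatroid $f$ realize $G$ with $f(s)=1$. Then $f$ has a minor $h$,
whose ground set is identified with $N$, such that the total size of $f$ is at
least $r+J(h)$.
\end{lemma}
\begin{proof}
From each class of twins keep a vertex of smallest rank. The restriction of
$f$ to the remaining vertices and $s$ realizes $G_0$, and the total size of
$f$ is at least
\begin{equation}\label{eq:weighted}
 7n^3\sum_{v\text{ small}}f(v)+n^2\sum_tf(u_t)+\sum_bf(b).
\end{equation}
Let $\delta$ be the maximum of $f(v)-1$ over the small vertices. Let $\gamma$
be the maximum of $0$ and of the numbers $f(u_t)-3$. By
Claim~\ref{claim:basic}~a), every small vertex $v$ has $f(v)\ge1$, and
\begin{equation}\label{eq:small}
 f(v|ys)\le\delta\quad\text{for every neighbor $y$ of $v$.}
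\end{equation}
Put $C=\{s,\alpha\}\cup\{d_t:t\in T\}$ and $g(A)=f(A|C)$. We show that in $g$
the vertices $u_t$ behave like a key system.

Fix a key $t$ and an owner $b$ of it. Let $Z$ be either the empty set or
$E_t\cup\{d_{t'}:t'\ne t\}$. Claim~\ref{claim:basic}~b), applied to the edges
$u_tb$, $d_tm_t$ and $\alpha\beta$ in turn, gives
$$
 f(u_t;b|Zs)\ge1,\qquad f(d_t|Zbs)\ge1,\qquad f(\alpha|Zbd_ts)\ge1.
$$
For the middle one note that $Zb$ contains no stranger to $t$, so $Zbm_t$ is
independent. By (\ref{eq:small}) we have $f(\alpha d_t|u_ts)\le2\delta$.
Therefore $f(u_t;\alpha d_t|Zbs)\ge2-2\delta$, and
\begin{equation}\label{eq:three}
 f(u_t;b\alpha d_t|Zs)\ge3-2\delta .
\end{equation}
With $Z=\emptyset$ this yields
\begin{equation}\label{eq:owner}
 f(u_t)\ge3-2\delta,\qquad g(u_t|b)\le\gamma+2\delta .
\end{equation}
With the other choice of $Z$ we have $CE_t=Zs\alpha d_t$, so (\ref{eq:three})
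yields
\begin{equation}\label{eq:eaves}
 g(u_t|E_t)\ge f(u_t|Zs)-f(\alpha)-f(d_t)\ge1-4\delta .
\end{equation}

Next fix a holder $b$, and let $S$ consist of the $\mu_b$ vertices $d_t$ for
which $b$ is a stranger to $t$. For each of them
$f(d_t|bs)\le f(d_t|m_ts)+f(m_t|bs)\le2\delta$. The chain rule and
Claim~\ref{claim:basic}~b), applied to the edges $d_tm_t$, give
$f(S|s)\ge\mu_b$. Hence
\begin{equation}\label{eq:stranger}
 f(b)-g(b)=f(b;C)\ge f(b;S|s)\ge\mu_b-2\mu_b\delta\ge\mu_b-n\delta .
\end{equation}

Put $\eps=\gamma+4\delta$. For $A\subseteq N$ let $u_A=\{u_i:i\in A\}$ and
$h(A)=g(u_A)$. Then $h$ is a minor of $f$. From (\ref{eq:owner}) and
(\ref{eq:eaves}) we get $g(u_i)\ge1-\eps$, and
$$
 g(b_i)\ge1-2\eps,\qquad g(b_A)\ge h(A)-|A|\eps .
$$
For $t=(i,B)$ they give
$g(u_t|u_B)\ge g(u_t|E_t)-g(u_B|E_t)\ge1-(|B|+1)\eps$. Consequently
\begin{align*}
 g(b_t)&\ge g(u_i)+g(u_t|u_i)-2\eps\\
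       &\ge g(u_i)+g(u_t|u_B)-g(u_i|u_B)-2\eps
        \ge2-h(i|B)-(|B|+4)\eps .
\end{align*}
There are at most $n$ holders, and $|N|+4\le n$. Adding these bounds and
(\ref{eq:stranger}),
$$
 \sum_bf(b)\ge\sum_b\mu_b+|N|+2|\mathcal R|+J(h)-n^2(\gamma+5\delta).
$$
By (\ref{eq:owner}), $\sum_t(f(u_t)-3)\ge\gamma-2n\delta$. So
(\ref{eq:weighted}) is at least
\[
 r+J(h)+7n^3\delta+n^2(\gamma-2n\delta)-n^2(\gamma+5\delta)\ge r+J(h).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Part b) is in Lemma~\ref{lemma:upper}. The linear scheme of that lemma and its
dual show that $\tau(G)\le r$ and $\tau(G^\bot)\le r$. Minors of aent
polymatroids are aent, so a) follows from Lemma~\ref{lemma:lower}.

For c) let the aent polymatroid $f$ realize $G^\bot$ with $f(s)=1$. Then
$f^\bot$ realizes $G$, and its total size does not exceed that of $f$. By
Lemma~\ref{lemma:lower} this size is at least $r+J(h)$ for a minor $h$ of
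$f^\bot$. By Claim~\ref{claim:minor}, $h$ differs by a modular function from
$k^\bot$, where $k$ is a minor of $f$. As $J$ is balanced and $k$ is aent,
$J(h)=J^\bot(k)\ge0$.
\end{proof}

\begin{corollary}\label{corr:gap}
There is a graph $G$ with $\tau(G)<\bar\tau(G^\bot)=\tau(G^\bot)$. The total
size of every linear scheme for $G$, over any finite field, is at least
$\tau(G^\bot)$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:graph} to $J=\MMRV^\bot$, which is not valid. Its dual
is $f\mapsto\MMRV(f\down)$, which is valid. The dual of a linear scheme for
$G$ is a scheme for $G^\bot$ whose total size is no larger.
\end{proof}

\section{Undecidability}\label{sec:main}

\begin{theorem}\label{thm:main}
No algorithm can decide, given a graph $G$, whether $\tau(G)=\tau(G^\bot)$. No
algorithm can decide, given a graph $G$ and an integer $r$, whether
$\tau(G)\ge r$. The same is true with $\bar\tau$ in place of $\tau$.
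\end{theorem}

We reduce from the halting problem of \emph{tag systems}. Such a system has a
finite alphabet $\Sigma$, a set $\Pi\subseteq\Sigma^2$, a word $\pi(p)$ for
each $p\in\Pi$, and an initial word $w_0$. If $w_t=pz$ with $p\in\Pi$, then
$w_{t+1}=z\pi(p)$. Otherwise the system halts at time $t$. It is undecidable
whether a given tag system halts \cite{cocke-minsky,wang}.

\begin{lemma}\label{lemma:machine}
From a tag system one can compute a finite set $N_0$, an element $y\in N_0$,
and a form $\Delta$ on $N_0$ which is non-negative on all polymatroids, with
the following properties.

\noindent{\upshape a)} If the system halts, then there is a distribution $\xi$
with $\Delta(f_\xi)=0$ in which $\xi_y$ is uniform on $2^k$ values for some
$k\ge1$.

\noindent{\upshape b)} If it does not halt, then $h(y)\le\Delta(h)$ for every
aent polymatroid $h$.
\end{lemma}

The proof takes the next three subsections. To each word $w_t$ we attach an
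element of an extension of $h$, starting from $y$. Every step of the
computation multiplies the rank of this element by $q$, up to an error term,
while the rank stays essentially bounded. The error terms grow exponentially
as well, but at a rate which does not depend on $q$. For large $q$ their
combined effect is therefore bounded, however long the computation is.

\subsection{Partial maps}\label{subsec:maps}

Let $c\ge1$ bound the lengths of the words $\pi(p)$. Let $K\ge2$ be the
absolute integer constant of Lemma~\ref{lemma:calculus} below, and put
$q=2(2K)^c$. Introduce the operator symbols
$$
 \oZ,\quad\oE,\quad\oR_\sigma\ \ (\sigma\in\Sigma),\quad
 \oL_p,\ \oV_{p,a}\ \ (p\in\Pi,\ 1\le a\le q).
$$
A \emph{product} is a finite string of these symbols. It acts from right to
left, and $1$ denotes the empty product. For a word $w=\sigma_1\dots\sigma_l$
put $\oR_w=\oR_{\sigma_l}\cdots\oR_{\sigma_1}$. The \emph{relations} are, with
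$\oV=\oV_{p,a}$,
\begin{equation}\label{eq:relations}
\begin{gathered}
 \oL_p\oR_\sigma=\oR_\sigma\oL_p,\qquad \oV\oR_\sigma=\oR_\sigma\oV,\qquad
 \oL_p\oZ=\oR_p\oZ,\qquad \oV\oZ=\oZ\oV,\\
 \oV\oE\oL_p=\oE\oR_{\pi(p)}\oV .
\end{gathered}
\end{equation}

Suppose that the system halts at time $t^*$. Then the relations are satisfied
by partial maps of a finite set $\Omega$, as follows. Choose $\Lambda\ge2$
bounding the lengths of $w_0,\dots,w_{t^*}$. The elements of $\Omega$ are the
pairs $(\varrho,z)$, where $\varrho$ is a sequence of length at most $t^*$
over $\{1,\dots,q\}$, and $z$ is a word of length at most $\Lambda$. Put
\begin{align*}
 \oR_\sigma(\varrho,z)&=(\varrho,z\sigma),\qquad \oL_p(\varrho,z)=(\varrho,pz),
   \qquad \oZ(\varrho,z)=(\varrho,\emptyset),\\
 \oE(\varrho,z)&=(\varrho,\emptyset)\quad\text{if $z=w_{|\varrho|}$},\\
 \oV_{p,a}(\varrho,z)&=(\varrho a,z)\quad\text{if $w_{|\varrho|}$ begins with $p$}.
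\end{align*}
A map is undefined if its condition fails or if the resulting word is too
long. The first line of (\ref{eq:relations}) is immediate. Both sides of the
last relation are defined at $(\varrho,z)$ exactly when $w_{|\varrho|}=pz$,
and then both equal $(\varrho a,\emptyset)$.

Two more properties will be used. For fixed $p$, the maps
$\oV_{p,1},\dots,\oV_{p,q}$ are injective, have disjoint images, and are
defined on the whole image of $\oE\oL_p$. Also, the image of
$\oE\oR_{w_0}\oZ$ is not empty.

\subsection{The penalty}

Let $\G$ be the set of products of length at most $|w_0|+c+3$. A
\emph{triangle} is a triple $(g,g',g'')$ of members of $\G$ such that either
$g=g'g''$ as strings, or $g''=1$ and $g$, $g'$ are the two sides of a
relation. In particular, $(g,g,1)$ and $(g,1,g)$ are triangles.

From now on $i,j,k$ denote distinct members of $\{1,2,3\}$. The ground set
$N_0$ consists of elements $x_i$, and of elements $g_{ij}$ and $\hat g_i$ for
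$g\in\G$. We identify $1_{ij}$ with $1_{ji}$, and call this element $e_{ij}$.
The distinguished element $y$ is $\hat g_1$ for $g=\oE\oR_{w_0}\oZ$.

\begin{definition}[coherent triples and images]\upshape
Let $h$ be a polymatroid whose ground set contains $N_0$. A triple
$u=(u_1,u_2,u_3)$ of elements is \emph{$\delta$-coherent} if, for all $i$ and
$j$,
$$
 h(u_i|x_i)\le\delta,\qquad h(u_j|u_ie_{ij})\le\delta .
$$
The triple $v$ is a \emph{$\delta$-image of $u$ under $g\in\G$} if both
triples are $\delta$-coherent and, for all $i$ and $j$,
$$
 h(v_i|u_jg_{ij})\le\delta,\qquad h(u_j|v_ig_{ij})\le\delta .
$$
For two triples put $\rho(u,v)=\max_ih(u_i|v_i)$.
\end{definition}

The function $\rho$ satisfies the triangle inequality, but it is not
symmetric. A $\delta$-coherent triple is a $\delta$-image of itself under $1$.

The \emph{penalty} $\eps=\eps(h)$ is the sum of the following terms, taken
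over all possible indices.
\begin{itemize}\setlength\itemsep{1pt}
\item[(P1)] $h(x_1)+h(x_2)+h(x_3)-h(x_1x_2x_3)$.
\item[(P2)] $h(g_{ij}|x_ix_j)$, $h(x_j|x_ig_{ij})$ and $h(g_{ij};x_i)$ for
$g\in\G$.
\item[(P3)] $h(g_{ik}|g'_{ij}g''_{jk})$ for each triangle $(g,g',g'')$.
\item[(P4)] $h(\hat g_i|x_i)$, $h(\hat g_j|\hat g_ie_{ij})$,
$h(\hat g_i|x_jg_{ij})$ and $h(x_j|\hat g_ig_{ij})$ for $g\in\G$.
\item[(P5)] For $p\in\Pi$, writing $d=\oE\oL_p$ and $d^a=\oV_{p,a}d$, the
terms $h\big(\hat d_2;(\oV_{p,a})_{12}\big)$ and
$\sum_ah(\hat d^a_1)-h(\hat d^1_1\dots\hat d^q_1)$.
\end{itemize}
Each term is non-negative on all polymatroids, so each is at most $\eps$. In
particular, $x=(x_1,x_2,x_3)$ is $\eps$-coherent, and $\hat g$ is an
$\eps$-image of $x$ under $g$. The form $\Delta$ will be a positive integer
multiple of $\eps$.

\begin{proof}[Proof of Lemma~\ref{lemma:machine}~a)]
Take the partial maps of Section~\ref{subsec:maps}. Let $x_1,x_2,x_3$ be
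independent uniform functions from $\Omega$ to the two-element field. Let
$\hat g_i$ be the restriction of $x_i$ to the image of $g$, and put
$$
 g_{ij}(\omega)=x_j(\omega)+x_i(g\omega),
$$
where a function evaluated at an undefined point is $0$. The terms (P1), (P2)
and (P4) clearly vanish. For a triangle we have
$g_{ik}(\omega)=g''_{jk}(\omega)+g'_{ij}(g''\omega)$, so (P3) vanishes.

As $\oV_{p,a}$ is injective, on its domain the function $(\oV_{p,a})_{12}$ is
uniform given $x_2$. Outside the domain it equals $x_2$. The domain contains
the image of $d$, so the first term of (P5) vanishes. The second one vanishes
because the images of the $d^a$ are disjoint. Finally, $y$ is the restriction
of $x_1$ to a non-empty set.
\end{proof}

\subsection{Growth}

In the distribution just described, coherent triples correspond to subsets of
$\Omega$, and images to images of subsets. The next lemma says that this
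calculus survives in every aent polymatroid, at the price of a constant factor
in the error for each step.

\begin{lemma}\label{lemma:calculus}
There is an absolute constant $K$ such that the following hold for every aent
polymatroid $h$ whose ground set contains $N_0$, every $\delta\ge\eps(h)$, and
every $g\in\G$.

\noindent{\upshape a)} Every $\delta$-coherent triple has a $K\delta$-image
under $g$ in some aent extension of $h$.

\noindent{\upshape b)} If $v$ and $v'$ are $\delta$-images of $u$ and $u'$
under $g$, and $\rho(u,u')\le\delta$, then $\rho(v,v')\le K\delta$.

\noindent{\upshape c)} Let $(g,g',g'')$ be a triangle. Let $v$ be a
$\delta$-image of $u$ under $g''$, let $w$ be a $\delta$-image of $v$ under
$g'$, and let $w'$ be a $\delta$-image of $u$ under $g$. Then $\rho(w,w')$ and
$\rho(w',w)$ are at most $K\delta$.

\noindent{\upshape d)} If $v$ is a $\delta$-image of $u$ under $g$, then
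$h(v_1)\ge h(u_1)-h(u_2;g_{12})-K\delta$.
\end{lemma}

The proof is in the Appendix. Fix an aent polymatroid $h$ on $N_0$. For a
product $W$ of any length define a triple $[W]$ by recursion. Put $[1]=x$.
For an operator symbol $g$, let $[gW]$ be a $K^{|W|+1}\eps$-image of $[W]$
under $g$, as provided by Lemma~\ref{lemma:calculus}~a). Each argument below
uses finitely many triples, so it takes place in a single aent extension,
still denoted by $h$. The letter $C$ stands for constants which can be
computed from the tag system. They may depend on $q$, but not on $h$ or $W$,
and may change from one occurrence to the next.

\begin{claim}\label{claim:words}
{\upshape a)} If $g\in\G$, then $\rho([g],\hat g)$ and $\rho(\hat g,[g])$ are
at most $C\eps$.

\noindent{\upshape b)} If $W'$ arises from $W$ by one application of a
relation, then $\rho([W],[W'])\le CK^{|W|}\eps$.

\noindent{\upshape c)} $\rho([WW'],[W])\le CK^{|WW'|}\eps$ for all products
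$W$ and $W'$.
\end{claim}
\begin{proof}
Fix a product $U$. In this paragraph an image means a $CK^{|U|}\eps$-image,
and two triples are close if $\rho$ is at most $CK^{|U|}\eps$ in both
directions. We show by induction on $|g|$ that every image $v$ of $[U]$ under
$g\in\G$ is close to $[gU]$. For $g=1$ this is Lemma~\ref{lemma:calculus}~b).
Otherwise write $g=g'g''$ with $g'$ a single symbol. Take an image $v''$ of
$[U]$ under $g''$, and an image $v'$ of $v''$ under $g'$. Then $v$ is close to
$v'$ by Lemma~\ref{lemma:calculus}~c). By induction $v''$ is close to
$[g''U]$, so $v'$ is close to $[gU]$ by Lemma~\ref{lemma:calculus}~b). The
induction has bounded length, so the constants remain of the form $C$. The
case $U=1$ proves a).

If $g$ and $g'$ are the two sides of a relation, then images of $[U]$ under
$g$ and under $g'$ are close, by Lemma~\ref{lemma:calculus}~c) for the
triangle $(g,g',1)$. Thus $[gU]$ is close to $[g'U]$. Now prefix further
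symbols one by one. Provided $C$ is large enough to cover the errors of the
images involved, Lemma~\ref{lemma:calculus}~b) shows that each symbol
multiplies the bound by $K$. This proves b). Part c) follows in the same way
from $\rho([W'],x)\le K^{|W'|}\eps$.
\end{proof}

For a word $w$ over $\Sigma$ let $\varphi(w)$ be the rank of the first member
of $[\oE\oR_w\oZ]$.

\begin{claim}\label{claim:growth}
If $w=pz$ with $p\in\Pi$, and $w'=z\pi(p)$, then
$\varphi(w')\ge q\varphi(w)-C(2K)^{|w|}\eps$.
\end{claim}
\begin{proof}
Write $\oV_a=\oV_{p,a}$, and let $d$ and $d^a$ be as in (P5). The relations
give
\begin{gather*}
 \oE\oR_w\oZ=\oE\oR_z\oR_p\oZ=\oE\oR_z\oL_p\oZ=d\,\oR_z\oZ,\\
 \oV_a\oE\oR_w\oZ=d^a\oR_z\oZ=\oE\oR_{\pi(p)}\oV_a\oR_z\oZ
   =\oE\oR_{w'}\oZ\oV_a .
\end{gather*}
Each line uses at most $2|w|$ applications of relations, on products of length
at most $|w|+c+3$. Put $u=[\oE\oR_w\oZ]$, $v^a=[\oV_a\oE\oR_w\oZ]$ and
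$u'=[\oE\oR_{w'}\oZ]$. By Claim~\ref{claim:words}, the numbers
$$
 \rho(u,\hat d),\qquad\rho(v^a,\hat d^a),\qquad\rho(v^a,u')
$$
are at most $\eta=C(2K)^{|w|}\eps$. We may assume that $\eta\ge\eps$ and that
$v^a$ is an $\eta$-image of $u$ under $\oV_a$.

The first bound and (P5) give $h(u_2;(\oV_a)_{12})\le2\eta$. Hence
$h(v^a_1)\ge\varphi(w)-(K+2)\eta$ by Lemma~\ref{lemma:calculus}~d). The second
bound and (P5) give, for each $a$,
$$
 h(v^a_1;v^1_1\dots v^{a-1}_1)\le
 h(\hat d^a_1;\hat d^1_1\dots\hat d^{a-1}_1)+q\eta\le(q+1)\eta .
$$
Using the third bound and the chain rule,
\[
 \varphi(w')\ge h(v^1_1\dots v^q_1)-q\eta\ge q\varphi(w)-q(K+q+4)\eta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:machine}~b)]
The words $w_t$ are defined for all $t$, and $|w_t|\le|w_0|+ct$. As
$q=2(2K)^c$, Claim~\ref{claim:growth} gives
$$
 q^{-t}\varphi(w_t)\le q^{-t-1}\varphi(w_{t+1})+C\,2^{-t}\eps .
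$$
Adding these for $t<l$ we get $\varphi(w_0)\le q^{-l}\varphi(w_l)+C\eps$, with
$C$ independent of $l$. By coherence,
$\varphi(w_l)\le h(x_1)+K^{|w_0|+cl+2}\eps$. Also
$h(y)\le\varphi(w_0)+C\eps$ by Claim~\ref{claim:words}~a). Altogether,
$$
 h(y)\le C\eps+q^{-l}\big(h(x_1)+K^{|w_0|+cl+2}\eps\big).
$$
This inequality refers only to the original polymatroid, and it holds for
every $l$. The last term tends to zero, so $h(y)\le C\eps$. Round this $C$ up
to a positive integer, and put $\Delta=C\eps$.
\end{proof}

\subsection{Breaking the symmetry}

The distribution in Lemma~\ref{lemma:machine}~a) is linear, so by itself it
cannot distinguish a graph from its dual. We use the randomness of $y$ to
produce Kaced's example.

\begin{lemma}\label{lemma:asym}
From a tag system one can compute a balanced form $J$ such that $J^\bot$ is
valid, and $J$ is valid if and only if the system does not halt.
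\end{lemma}
\begin{proof}
Add a set $Q$ of five new elements to $N_0$. Let $D(h)$ be the value of
$\MMRV^\bot$ on the restriction of $h$ to $Q$, and let $C_0$ be the sum of the
absolute values of its coefficients. Then $|D(h)|\le C_0h(Q)$ for every
polymatroid $h$. Define
$$
 J_0(h)=D(h)+C_0\big(\Delta(h)+h(Q|y)\big),\qquad J(h)=J_0(h\down).
$$
The form $J$ is balanced. If the system does not halt, then
$$
 h(Q)\le h(y)+h(Q|y)\le\Delta(h)+h(Q|y)
$$
for all aent $h$. So $J_0$ is valid, and then so is $J$.

Suppose that the system halts. By Theorem~\ref{thm:kaced} and continuity, some
distribution with dyadic probabilities makes $\MMRV^\bot$ negative. Take
enough independent copies of the distribution in
Lemma~\ref{lemma:machine}~a), and generate this dyadic distribution on $Q$ as
a function of the uniform variable $y$. The resulting entropic polymatroid $h$
has $J_0(h)=D(h)<0$. Since $D$ is balanced, $J_0$ is non-negative on modular
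polymatroids. Therefore $J(h)\le J_0(h)<0$.

Finally, let $h$ be aent. Since $h^\bot\down=h^\bot$, we have
$J^\bot(h)=J_0(h^\bot)\ge D(h^\bot)$. By Claim~\ref{claim:minor}, the
restriction of $h^\bot$ to $Q$ differs by a modular function from $k^\bot$,
where $k$ is a minor of $h$. Hence
$D(h^\bot)=\MMRV(k^{\bot\bot})=\MMRV(k\down)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a tag system, compute $J$ by Lemma~\ref{lemma:asym}, and then $G$ and
$r$ by Theorem~\ref{thm:graph}. In every case
$\bar\tau(G^\bot)=\tau(G^\bot)=r$. If the system does not halt, then
$\bar\tau(G)=\tau(G)=r$. If it halts, then $\bar\tau(G)\le\tau(G)<r$. An
algorithm for any of the listed problems would decide whether the system
halts.
\end{proof}

\section{Conclusion and open problems}\label{sec:conclusion}

Every balanced information inequality is an exact bound on the total share
size of some graph, and it cannot be decided whether this quantity is
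preserved by duality. The counterpart of Theorem~\ref{thm:graph} for network
coding is due to Chan and Grant \cite{chan-grant}. Farr\`as, Kaced, Mart\'\i n
and Padr\'o \cite{FKMP} improved the Shannon bounds for some small graphs by
using extension properties such as Lemma~\ref{lemma:AK}.
Theorem~\ref{thm:main} limits every method of this kind. If proofs in a sound
system can be enumerated, then for some graph the system fails to prove the
true bound $\tau(G)\ge r$; otherwise the non-halting tag systems could be
enumerated.

Several ideas in the proofs come from earlier work. The asymmetry under
duality rests on Kaced's distribution \cite{kaced}, which Csirmaz
\cite{csirmaz} brought into secret sharing. Encoding maps by points on the
sides of a triangle goes back to von Staudt, and was used for entropy by
K\"uhne and Yashfe \cite{kuhne-yashfe}. Yashfe \cite{yashfe} obtained new
points in almost entropic polymatroids as intersections of three lines, and
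Lemma~\ref{lemma:calculus} is a version of this technique with error terms.
Sun \cite{sun} combined repeated doubling with a linear penalty to show that
cones of rank functions of subspaces are not polyhedral. Geometric weights
which absorb the growing cost of a long derivation appear in the work of
Mehta, Slofstra and Zhao \cite{MSZ}. The decision problem for unconditional
inequalities, which underlies Lemma~\ref{lemma:machine}, is discussed in
\cite{AKNS}.

Our graphs depend on weighting some vertices heavily by means of twins. Twins
have no effect on the largest share, so the method leaves the following
question open.

\begin{problem}
Does Theorem~\ref{thm:main} hold for the largest share in place of the total
size?
\end{problem}

\noindent
When the tag system halts, the saving $r-\tau(G)$ provided by the proof tends
to zero with the running time. Nothing follows about approximation.

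\begin{problem}
Can $\tau(G)$ be computed to any prescribed precision?
\end{problem}

\noindent
In Corollary~\ref{corr:gap} the gap is tiny compared to the total size.

\begin{problem}
Is the ratio $\tau(G^\bot)/\tau(G)$ bounded over all graphs?
\end{problem}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lemma:calculus}]
All constants in the $O(\cdot)$ notation are absolute. Write $X\preceq Y$ for
$h(X|Y)=O(\delta)$. This relation is transitive and compatible with unions,
and these properties are used a bounded number of times. We start with three
observations.

First, for every $g\in\G$, by (P1) and (P2),
\begin{align}\label{eq:F1}
 h(g_{jk};x_ix_j)&=h(g_{jk};x_j)+h(g_{jk};x_i|x_j)\\
 &\le h(g_{jk};x_j)+h(x_k;x_i|x_j)+h(g_{jk}|x_jx_k)=O(\delta).\nonumber
\end{align}
Second, for all $g',g''\in\G$, by (P2) and (\ref{eq:F1}),
\begin{equation}\label{eq:F2}
 h(x_i;g'_{ij}g''_{jk})\le h(x_i;g'_{ij})+h(x_ig'_{ij};g''_{jk})=O(\delta),
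\end{equation}
because $x_ig'_{ij}\preceq x_ix_j$. Third, there is a \emph{cancellation
rule}: if $XX'\preceq Y$, $h(Z;Y)=O(\delta)$ and $X\preceq X'Z$, then
$X\preceq X'$. Indeed,
$$
 h(X|X')=h(X|X'Z)+h(X;Z|X')\le h(X|X'Z)+h(Y;Z)+h(XX'|Y).
$$

\smallskip
a) Let $u$ be $\delta$-coherent. Fix $i$, let $j,k$ be the other two indices,
and put
$$
 A=x_i,\qquad B=u_jg_{ij},\qquad C=u_kg_{ik}.
$$
As $B\preceq x_ix_j$ and $C\preceq x_ix_k$, (P1) gives $h(B;C|A)=O(\delta)$.
Coherence of $u$ and the triangle $(g,g,1)$ give $C\preceq Be_{jk}$. So, by
(\ref{eq:F1}),
$$
 h(A;C|B)\le h(AB;e_{jk})+O(\delta)\le h(x_ix_j;e_{jk})+O(\delta)=O(\delta).
$$
Exchanging $j$ and $k$ shows that $h(A;B|C)=O(\delta)$.

Adjoin an element $v_i$ by Lemma~\ref{lemma:AK}. Then $h(v_i)=h(AB;C)$, and
therefore
$$
 h(v_i|A)=h(B;C|A),\quad h(v_i|B)=h(A;C|B),\quad h(A;B|v_i)=h(A;B|C).
$$
All three are $O(\delta)$. Thus $v_i\preceq x_i$ and $v_i\preceq u_jg_{ij}$.
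Since $u_j\preceq x_j\preceq x_ig_{ij}$, we also have
$$
 h(u_j|v_ig_{ij})\le h(u_j|x_ig_{ij})+h(A;B|v_i)=O(\delta).
$$
To get the same two relations with $k$ in place of $j$, note that
$g_{ij}\preceq g_{ik}e_{jk}$. Hence
$$
 v_i\preceq u_jg_{ij}\preceq u_kg_{ik}e_{jk},\qquad
 u_k\preceq u_je_{jk}\preceq v_ig_{ik}e_{jk}.
$$
In both relations $e_{jk}$ can be cancelled, using $Y=x_ix_k$ and
(\ref{eq:F1}).

Do this for $i=1,2,3$ in turn. It remains to check that $v$ is coherent. The
triangle $(g,1,g)$ gives $g_{ik}\preceq e_{ij}g_{jk}$, so
$$
 v_j\preceq u_kg_{jk}\preceq v_ig_{ik}g_{jk}\preceq v_ie_{ij}g_{jk}.
$$
Cancel $g_{jk}$, using $Y=x_ix_j$ and (\ref{eq:F1}).

\smallskip
b) We have $v_i\preceq u_jg_{ij}\preceq u'_jg_{ij}\preceq v'_ig_{ij}$. Cancel
$g_{ij}$, using $Y=x_i$ and (P2).

\smallskip
c) Put $Z=g'_{ij}g''_{jk}$. By (P3), $g_{ik}\preceq Z$. Thus in the sequence
$w_i,v_j,u_k,w'_i$ any two consecutive members $X$, $X'$ satisfy
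$X\preceq X'Z$ and $X'\preceq XZ$. Consequently $w_i\preceq w'_iZ$ and
$w'_i\preceq w_iZ$. Cancel $Z$, using $Y=x_i$ and (\ref{eq:F2}).

\smallskip
d) Since $u_2\preceq v_1g_{12}$,
$$
 h(v_1)\ge h(u_2|g_{12})-O(\delta)=h(u_2)-h(u_2;g_{12})-O(\delta).
$$
Since $u_1\preceq u_2e_{12}$, and $h(u_1;e_{12})=O(\delta)$ by (P2), we have
in the same way $h(u_2)\ge h(u_1)-O(\delta)$.

\smallskip
Take for $K$ an integer, at least $2$, which exceeds all the implied
constants.
\end{proof}

\end{document}
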